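\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Divisors of exponential degree]{Singularities of divisors of exponential degree on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a simple complex abelian variety of dimension $g$ every
divisor of degree less than $\frac{1}{54}(3/2)^{g}$ is normal. More
generally, in each fixed codimension the theorems of Koll\'{a}r,
Ein-Lazarsfeld and Hacon on singularities of theta divisors remain true up to
a degree exponential in $g$.
\end{abstract}

\maketitle

\section{Introduction}

We wish to know how large the degree $h^{0}(L)$ of an ample line bundle $L$ on
a complex abelian variety $A$ of dimension $g$ must be before a divisor
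\begin{equation*}
D\in |NL|
\end{equation*}
can have bad singularities. For a principal polarization $\Theta$ the
singularities are mild. Koll\'{a}r (\cite{K}, Theorem 17.13) proved that
$(A,\Theta )$ is log canonical. Ein and Lazarsfeld \cite{EL} proved that an
irreducible theta divisor is normal with rational singularities, and Hacon
\cite{H1} that $(A,\frac{1}{N}D)$ is log terminal if
$\lfloor \frac{1}{N}D\rfloor =0$. Clemens and Hacon \cite{CH} derived this
last result from a twisted form of the Green-Lazarsfeld generic vanishing
theorem.

Polarizations of degree two were treated by Hacon \cite{H2} and by Debarre and
Hacon \cite{DH}. For simple $A$, Debarre and Hacon also extended the above
results to the range $h^{0}(L)<2\sqrt{g}-1$, and conjectured them for
\begin{equation}
h^{0}(L)<g.  \label{linear}
\end{equation}
Pareschi \cite{P} proved this conjecture, and Jiang and Liu \cite{JL} studied
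the same range for abelian varieties which need not be simple. The
cohomological inequality behind (\ref{linear}) is sharp, as Pareschi points
out. To our knowledge, nothing better than (\ref{linear}) has been proved for
all simple $A$, even if one asks only for normality.

We will show that in each fixed codimension the true threshold is exponential.
Our main result needs no hypothesis on $A$. Let $\kappa (Z)$ denote the
Kodaira dimension of a desingularization of a subvariety $Z\subset A$, and put
\begin{equation*}
\gamma _{1}=1,\qquad \gamma _{2}=\frac{1}{24},\qquad
\gamma _{c}=(6c)^{-4c}\quad (c\geq 3).
\end{equation*}

\begin{theorem}
\label{main}Let $L$ be an ample line bundle on an abelian variety $A$ and let
$D\in |NL|$. Let $Z$ be an irreducible component, of codimension $c$ in $A$,
of one of the following:

i) the locus where $(A,\frac{1}{N}D)$ is not log canonical;

ii) the locus where $(A,\frac{1}{N}D)$ is not log terminal, assuming
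$\lfloor \frac{1}{N}D\rfloor =0$;

iii) the locus where $D$ fails to be normal with rational singularities,
assuming that $N=1$ and $D$ is prime.

\noindent Then
\begin{equation*}
h^{0}(L)\geq \gamma _{c}\left( 1+\frac{1}{c}\right) ^{\kappa (Z)}.
\end{equation*}
\end{theorem}

Here and below, log terminal means Kawamata log terminal. For fixed $c$ the
theorem says that $Z$ is pulled back from a quotient of $A$ whose dimension is
at most logarithmic in the degree. If $A$ is simple, then
$\kappa (Z)=\dim Z$, and we obtain:

\begin{theorem}
\label{simple}Let $A$ be simple of dimension $g$, let $2\leq c\leq g$, and let
$L$ be ample with
\begin{equation}
h^{0}(L)<\gamma _{c}\left( 1+\frac{1}{c}\right) ^{g-c}.  \label{range}
\end{equation}

i) Every $D\in |L|$ is prime and normal, and has rational singularities
outside a closed subset of codimension $>c$ in $A$.

ii) If $D\in |NL|$ is not $N$ times a prime divisor, then $(A,\frac{1}{N}D)$
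is log terminal outside a closed subset of codimension $>c$.

iii) For every $D\in |NL|$ and every subvariety $Z\subset A$ of codimension
$j$, where $2\leq j\leq c$,
\begin{equation*}
\mathrm{mult}_{Z}D<jN.
\end{equation*}
\end{theorem}

\begin{proof}
On a simple abelian variety a nef line bundle is ample or numerically trivial.
If $L_{1}$ and $L_{2}$ are ample, the Hodge inequalities give
$L_{1}^{i}\cdot L_{2}^{g-i}\geq g!$ for all $i$, so that
$h^{0}(L_{1}\otimes L_{2})\geq 2^{g}$. Suppose that a prime divisor $E$ occurs
in $D\in |NL|$ with coefficient at least $N$. Then $L(-E)$ is nef. Since
$h^{0}(L)<2^{g}$, it is numerically trivial, and so $D=NE$. Thus either
$\lfloor \frac{1}{N}D\rfloor =0$, or $D$ is $N$ times a prime divisor
numerically equivalent to $L$.

The right side of (\ref{range}) is a decreasing function of $c$. So by Theorem
\ref{main} the loci in its parts ii) and iii), which contain no divisor, have
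codimension $>c$. This gives ii). It also gives i), because a hypersurface
which is smooth in codimension one is normal. Finally, if
$\mathrm{mult}_{Z}D\geq jN$, the divisor obtained by blowing up $Z$ has
discrepancy $\leq -1$ for $(A,\frac{1}{N}D)$. So $Z$ lies in one of these two
loci, and iii) follows.
\end{proof}

In particular, on a simple abelian variety every divisor of degree less than
\begin{equation*}
\frac{1}{54}\left( \frac{3}{2}\right) ^{g}
\end{equation*}
is normal. This improves on (\ref{linear}) for all $g\geq 17$. For each
$g\geq 2$ there are non-normal prime divisors of degree $2^{g-1}$ on simple
abelian varieties (see \S \ref{ex}). So for each fixed $c$ an exponential
bound is the best that one can have.

Two questions are left open. We do not determine the best base of the
exponential, which for normality lies between $3/2$ and $2$. More importantly,
our base tends to $1$ as $c$ grows. For example, if
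$h^{0}(L)\leq e^{\sqrt{g}}$ and $g$ is large, we may take
$c=\lfloor \sqrt{g/(4\log g)}\rfloor $, but we say nothing about singularities
of much larger codimension. For log terminality at every point we do not
improve (\ref{linear}).

The idea of the proof is as follows. As in the papers cited above, vanishing
theorems give sections of $L\otimes \alpha $ which vanish on $Z$, for all
$\alpha \in \mathrm{Pic}^{0}(A)$. Their differentials generically generate
$\mathcal{N}^{\vee }\otimes L$, where $\mathcal{N}$ is the normal bundle of
$Z$. If $Z$ is of general type, all twists of $\omega _{Z}$ have sections too.
So in the adjunction formula
\begin{equation*}
L^{c}|_{Z}=\omega _{Z}\otimes \det (\mathcal{N}^{\vee }\otimes L)
\end{equation*}
the right side behaves like a product of $c+1$ line bundles, each of degree at
least one. A Brunn-Minkowski inequality then produces a constant times
$(c+1)^{\dim Z}$ sections. They all extend to $A$, where there are only
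$c^{g}h^{0}(L)$.

We construct the sections in \S \ref{cont} and prove the extension statement
in \S \ref{kos}. The main point is the Brunn-Minkowski inequality for
determinants in \S \ref{lead}, which is needed because $\mathcal{N}$ does not
split. The count is made in \S \ref{count} on \'{e}tale covers of large
degree, a method due to Pardini \cite{Pa} and developed by Barja \cite{Ba}.
The closest precedent for the count is the continuous Castelnuovo inequality
of Barja, Pardini and Stoppino \cite{BPS}, which concerns the powers of a
single line bundle. The use of leading terms goes back to Okounkov \cite{O}. A
lemma of linear algebra is deferred to the Appendix.

\section{Continuous sections\label{cont}}

Write $\hat{A}=\mathrm{Pic}^{0}(A)$. A coherent sheaf $\mathcal{F}$ on $A$ is
\textit{M-regular} if, for every $i>0$, the set
\begin{equation*}
\{\alpha \in \hat{A}:H^{i}(\mathcal{F}\otimes \alpha )\neq 0\}
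\end{equation*}
has codimension $>i$. Pareschi and Popa (\cite{PP}, Proposition 2.13) show
that, for such a sheaf and any dense Zariski open set $U_{0}\subset \hat{A}$,
the evaluation map
\begin{equation}
\bigoplus\nolimits_{\alpha \in U_{0}}H^{0}(\mathcal{F}\otimes \alpha )\otimes
\alpha ^{-1}\rightarrow \mathcal{F}  \label{cgg}
\end{equation}
is surjective.

Let $D\in |NL|$ and $\Delta =\frac{1}{N}D$. The three loci in Theorem
\ref{main} are the zero sets of the multiplier ideals
$\mathcal{J}((1-\varepsilon )\Delta )$, for small $\varepsilon >0$, and
$\mathcal{J}(\Delta )$, and of the adjoint ideal $\mathrm{adj}(D)$. (See
\cite{L}, \S 9.3, and \cite{EL}, Proposition 3.1.) We need the following known
fact.

\begin{lemma}
\label{mreg}The sheaf $\mathcal{J}\otimes L$ is M-regular in each of these
cases:

i) $\mathcal{J}=\mathcal{J}(t\Delta )$ with $0<t<1$ rational;

ii) $\mathcal{J}=\mathcal{J}(\Delta )$ with $\lfloor \Delta \rfloor =0$;

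iii) $\mathcal{J}=\mathrm{adj}(D)$ with $N=1$ and $D$ prime.
\end{lemma}

Case i) follows from Nadel vanishing. The other two are Proposition 5.1 of
\cite{JL}, and rest on generic vanishing and decompositions of Chen-Jiang type
\cite{CJ}.

Let $Z\subset A$ be an irreducible subvariety of codimension $c\geq 1$. We say
that $L$ \textit{cuts out $Z$ continuously} if there is a dense Zariski open
set $U\subset \hat{A}^{c}$ such that, for each
$(\alpha _{1},\ldots ,\alpha _{c})\in U$, there are sections
\begin{equation*}
s_{i}\in H^{0}(\mathcal{I}_{Z}\otimes L\otimes \alpha _{i}),\qquad
1\leq i\leq c,
\end{equation*}
which generate $\mathcal{I}_{Z}$ at the generic point of $Z$.

\begin{proposition}
\label{cut}If $Z$ is as in Theorem \ref{main}, then $L$ cuts out $Z$
continuously.
\end{proposition}

\begin{proof}
Let $\mathcal{J}_{0}$ be the ideal named above which defines the locus in
question, and let $t\leq 1$ be the log canonical threshold of $\Delta $ at the
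generic point of $Z$. If $t<1$, put $\mathcal{J}=\mathcal{J}(t\Delta )$. If
$t=1$, which can happen only in cases ii) and iii), put
$\mathcal{J}=\mathcal{J}_{0}$. In either case $\mathcal{J}\otimes L$ is
M-regular, and the zero set of $\mathcal{J}$ contains $Z$ and is contained in
that of $\mathcal{J}_{0}$. Near the generic point of $Z$ the pair
$(A,t\Delta )$ is log canonical. So there $\mathcal{J}$ is the ideal of a
reduced union of log canonical centers, and therefore equals
$\mathcal{I}_{Z}$.

Fix a smooth point $p\in Z$ at which $\mathcal{J}=\mathcal{I}_{Z}$. Let
$U_{0}$ be the open set where $h^{0}(\mathcal{J}\otimes L\otimes \alpha )$ is
minimal. Over $U_{0}$ these spaces of sections form a vector bundle
$\mathcal{V}$. By (\ref{cgg}) some $c$ elements of the total space of
$\mathcal{V}$ have independent differentials at $p$. This is an open condition
on the $c$-fold product of the total space, and the projection of that product
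to $U_{0}^{c}$ is an open map.
\end{proof}

Our second supply of sections comes from the canonical bundle. Let $B$ be the
identity component of the stabilizer of $Z$ in $A$, and let $\bar{X}$ be a
desingularization of
\begin{equation*}
\bar{Z}=Z/B\subset \bar{A}=A/B.
\end{equation*}
By Ueno's theorem (\cite{U}, Theorem 10.9), $\bar{X}$ is of general type and
$\kappa (Z)=\dim \bar{Z}$. By Theorem 3 of \cite{EL}, a desingularization of a
subvariety of general type of an abelian variety has $\chi (\omega )>0$. By
generic vanishing \cite{GL}, $\chi (\omega _{\bar{X}})$ is the value of
$h^{0}(\omega _{\bar{X}}\otimes \beta )$ for general $\beta $. So by
semicontinuity
\begin{equation}
h^{0}(\omega _{\bar{X}}\otimes \beta )\geq 1\qquad \text{for all }\beta \in
\mathrm{Pic}^{0}(\bar{X}).  \label{chi}
\end{equation}

\section{The Koszul complex\label{kos}}

Let $Y\subset A$ be a reduced closed subscheme of pure codimension $c$, and
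let
\begin{equation*}
f:X\rightarrow Y
\end{equation*}
be the disjoint union of desingularizations of its components. We trivialize
$\omega _{A}$, so that $\omega _{Y}=\det \mathcal{N}$ on the smooth locus of
$Y$. If $M$ is a line bundle, a section $s$ of $\mathcal{I}_{Y}\otimes M$
gives a section $ds$ of $\mathcal{N}^{\vee }\otimes M$ there. The next lemma
is a global version of the principle that Jacobian determinants multiply
canonical forms into regular functions (compare \cite{LS}).

\begin{lemma}
\label{extend}Let $M$ and $H$ be ample line bundles on $A$, and let
\begin{equation*}
s_{1},\ldots ,s_{c}\in H^{0}(\mathcal{I}_{Y}\otimes M),\qquad \sigma \in
H^{0}(X,\omega _{X}),\qquad h\in H^{0}(A,H).
\end{equation*}
Then there is a section of $M^{c}\otimes H$ over $A$ which agrees with
\begin{equation*}
h\cdot \langle \sigma ,ds_{1}\wedge \ldots \wedge ds_{c}\rangle
\end{equation*}
on a dense open subset of $Y$.
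\end{lemma}

\begin{proof}
Let $K$ be the Koszul complex of $s_{1},\ldots ,s_{c}$, with
$\bigwedge^{j}\mathbb{C}^{c}\otimes M^{-j}$ in degree $-j$. We do not assume
that it is a resolution. It has an augmentation
$\varepsilon :K\rightarrow \mathcal{O}_{Y}$, and
$K^{\vee }[c]\cong K\otimes M^{c}$. We have
$\mathcal{E}xt^{i}(\mathcal{O}_{Y},\mathcal{O}_{A})=0$ for $i<c$, while
$\mathcal{E}xt^{c}(\mathcal{O}_{Y},\mathcal{O}_{A})$ is the dualizing sheaf
$\omega _{Y}$. So the trace map, the dual of $\varepsilon $, and
$\varepsilon $ itself give morphisms in the derived category
\begin{equation}
f_{*}\omega _{X}\rightarrow \omega _{Y}\rightarrow
R\mathcal{H}om(\mathcal{O}_{Y},\mathcal{O}_{A})[c]\rightarrow K\otimes
M^{c}\rightarrow \mathcal{O}_{Y}\otimes M^{c}.  \label{comp}
\end{equation}
Near a general point of a component of $Y$ write
$\mathcal{I}_{Y}=(x_{1},\ldots ,x_{c})$ and $s_{i}=\sum a_{ij}x_{j}$. The
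exterior powers of $(a_{ij})$ lift $\varepsilon $ to a map from $K$ to the
Koszul resolution of $\mathcal{O}_{Y}$. So there the composition (\ref{comp})
is multiplication by $\pm \det (a_{ij})$. In other words it is, up to sign,
contraction with $ds_{1}\wedge \ldots \wedge ds_{c}$.

Now tensor (\ref{comp}) with $H$. Each term of $K\otimes M^{c}\otimes H$ is a
sum of ample line bundles, and so has no higher cohomology. Therefore
\begin{equation*}
H^{0}(A,M^{c}\otimes H)\rightarrow \mathbb{H}^{0}(A,K\otimes M^{c}\otimes H)
\end{equation*}
is surjective. So the image of $h\sigma $ in
$H^{0}(\mathcal{O}_{Y}\otimes M^{c}\otimes H)$ is the restriction of a section
over $A$.
\end{proof}

\section{Leading terms of determinants\label{lead}}

Let
\begin{equation*}
\mathcal{O}=\mathbb{C}[[z_{1},\ldots ,z_{k}]],\qquad k\geq 1.
\end{equation*}
For $0\neq \varphi \in \mathcal{O}$ let $v(\varphi )\in \mathbb{Z}^{k}$ be the
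lexicographically least exponent which occurs in $\varphi $. Then
$v(\varphi \psi )=v(\varphi )+v(\psi )$. If $V\subset \mathcal{O}$ is a
finite-dimensional subspace, the set $v(V)$ of values of its non-zero elements
has cardinality $\dim V$. To count such values we use a well-known discrete
form of the Brunn-Minkowski inequality (see for instance \cite{GT}).

\begin{lemma}
\label{bm}For non-empty finite sets
$T_{1},\ldots ,T_{p}\subset \mathbb{Z}^{k}$,
\begin{equation*}
\left| T_{1}+\ldots +T_{p}+\{0,\ldots ,p-1\}^{k}\right| ^{1/k}\geq
\sum\nolimits_{i}|T_{i}|^{1/k}.
\end{equation*}
\end{lemma}

\begin{proof}
Apply the usual inequality to the compact sets $T_{i}+[0,1]^{k}$.
\end{proof}

Now let $W\subset \mathcal{O}^{c}$ be a non-zero finite-dimensional
$\mathbb{C}$-subspace. We write
\begin{equation*}
\det W\subset \mathcal{O}
\end{equation*}
for the span of all $\det (w_{1},\ldots ,w_{c})$ with $w_{i}\in W$. The
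\textit{rank} of a subspace $W^{\prime }\subset W$ is the dimension of its
span over the fraction field of $\mathcal{O}$. We call $W$ \textit{balanced}
if
\begin{equation*}
c\cdot \dim W^{\prime }\leq \dim W\cdot \mathrm{rk}\,W^{\prime }
\end{equation*}
for all subspaces $W^{\prime }\subset W$.

\begin{lemma}
\label{group}Suppose that a finite abelian group $G$ acts linearly on $W$ and
preserves the ranks of subspaces. Suppose that $W$ has a basis of eigenvectors
with pairwise distinct characters, and that this basis can be partitioned into
$c$-tuples of rank $c$. Then $W$ is balanced.
\end{lemma}

\begin{proof}
Put $r=\dim W$ and
$\lambda (W^{\prime })=c\dim W^{\prime }-r\,\mathrm{rk}\,W^{\prime }$. Then
\begin{equation*}
\lambda (W^{\prime }+W^{\prime \prime })+\lambda (W^{\prime }\cap
W^{\prime \prime })\geq \lambda (W^{\prime })+\lambda (W^{\prime \prime }).
\end{equation*}
So among the subspaces which maximize $\lambda $ there is a largest one
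$W_{0}$. It is $G$-stable, and so it is spanned by some of the given
eigenvectors. It contains at most $\mathrm{rk}\,W_{0}$ members of each of the
$r/c$ tuples. Thus $\lambda (W_{0})\leq 0$.
\end{proof}

Similarly we call a family of $r$ vectors in a $c$-dimensional vector space,
over any field, \textit{balanced} if each subspace $E$ contains at most
$\frac{r}{c}\dim E$ of them. The Rado-Horn theorem \cite{Ho}, \cite{R} says
that a finite family of vectors is a disjoint union of $r$ independent
subfamilies provided that each subspace $E$ contains at most $r\dim E$ of its
members. Repeating each vector $c$ times, we deduce:
\begin{equation}
\begin{array}{l}
\text{a balanced family of }r\text{ vectors contains }r\text{ bases} \\
\text{which together use each vector exactly }c\text{ times.}
\end{array}
\label{rh}
\end{equation}
Put
\begin{equation*}
\epsilon _{1}=1,\qquad \epsilon _{2}=\frac{1}{3},\qquad
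\epsilon _{c}=\frac{1}{4c}(225c^{3})^{-c}\quad (c\geq 3).
\end{equation*}
In the Appendix we prove:

\begin{lemma}
\label{same}Let $u_{1},\ldots ,u_{r}$ be a balanced family in
$\mathbb{C}^{c}$. There are subsets $J_{1},\ldots ,J_{c}$ of
$\{1,\ldots ,r\}$, each with at least $\epsilon _{c}r$ elements, such that
$u_{j_{1}},\ldots ,u_{j_{c}}$ is a basis whenever $j_{i}\in J_{i}$ for all
$i$.
\end{lemma}

We can now show that the leading terms of $\det W$ behave as if $W$ were a
direct sum of $c$ large spaces of rank one.

\begin{proposition}
\label{det}Let $W\subset \mathcal{O}^{c}$ be balanced of dimension $r$. There
are finite sets $T_{1},\ldots ,T_{c}\subset \mathbb{Z}^{k}$ with
\begin{equation*}
|T_{i}|\geq \frac{\epsilon _{c}}{c}\,r,\qquad
T_{1}+\ldots +T_{c}\subset v(\det W).
\end{equation*}
\end{proposition}

\begin{proof}
Step 1: Restriction to an arc.

Let $V\subset \mathcal{O}$ be the span of all minors, of all sizes, of
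matrices with columns in $W$. It is finite-dimensional. Choose an integer $Q>1$
greater than $c$ times every coordinate of every element of $v(V)$, and put
\begin{equation*}
\ell (a)=\sum\nolimits_{j}a_{j}Q^{k-j}\qquad (a\in \mathbb{Z}^{k}).
\end{equation*}
Then $\ell $ is injective on the set of sums of $c$ elements of $v(V)$. Also
$\ell (a^{\prime })>\ell (a)$ whenever $a\in v(V)$ and
$a^{\prime }\in \mathbb{Z}_{\geq 0}^{k}$ is lexicographically greater than
$a$. So the substitution
\begin{equation*}
z_{j}=t^{Q^{k-j}}
\end{equation*}
takes each non-zero $\varphi \in V$ to a power series of order
$\ell (v(\varphi ))$. In particular it embeds $W$ in $\mathbb{C}((t))^{c}$ and
preserves the ranks of subspaces. So every $\mathbb{C}$-basis of $W$ becomes a
balanced family over $\mathbb{C}((t))$.

Step 2: Choice of a lattice.

This step is a form of Langton's semistable reduction \cite{La}. For a
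$\mathbb{C}[[t]]$-lattice $\Lambda \subset \mathbb{C}((t))^{c}$, let
$\nu (\Lambda )$ be the order of the determinant of a basis of $\Lambda $. For
$w\neq 0$, let $\mathrm{ord}_{\Lambda }w$ be the largest $j$ such that
$w\in t^{j}\Lambda $, and call the class of $t^{-j}w$ in $\Lambda /t\Lambda $
the leading vector of $w$. Then
\begin{equation}
\mathrm{ord}\,\det (w_{1},\ldots ,w_{c})\geq \nu (\Lambda
)+\sum\nolimits_{i}\mathrm{ord}_{\Lambda }w_{i},  \label{ord}
\end{equation}
with equality if the leading vectors are independent.

To a lattice $\Lambda $ and a $\mathbb{C}$-basis $w_{1},\ldots ,w_{r}$ of $W$
we attach the integer
\begin{equation*}
\Phi =r\,\nu (\Lambda )+c\sum\nolimits_{j}\mathrm{ord}_{\Lambda }w_{j}.
\end{equation*}
Summing (\ref{ord}) over the $r$ bases given by (\ref{rh}), we find
$\Phi \leq r\cdot \max \ell (v(\det W))$. So we may choose the lattice and the
basis to maximize $\Phi $. Let $u_{j}$ be the leading vector of $w_{j}$.

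The $w_{j}$ of any given order have independent leading vectors. Otherwise we
could replace one of them by a combination of higher order and increase
$\Phi $. So each order occurs at most $c$ times.

Also the family $u_{1},\ldots ,u_{r}$ is balanced. For let
$E\subset \Lambda /t\Lambda $ be a subspace which contains exactly $r_{E}$ of
the $u_{j}$, and let $\Lambda ^{\prime }\subset \Lambda $ be its preimage.
Then $\nu (\Lambda ^{\prime })=\nu (\Lambda )+c-\dim E$. In passing to
$\Lambda ^{\prime }$, the order of $w_{j}$ is unchanged if $u_{j}\in E$, and
drops by one otherwise. So $\Phi $ changes by
\begin{equation*}
r(c-\dim E)-c(r-r_{E})=c\,r_{E}-r\dim E,
\end{equation*}
which must therefore be $\leq 0$.

Now take $J_{1},\ldots ,J_{c}$ as in Lemma \ref{same}, and let
\begin{equation*}
P_{i}=\{\mathrm{ord}_{\Lambda }w_{j}:j\in J_{i}\}\subset \mathbb{Z}.
\end{equation*}
Then $|P_{i}|\geq \epsilon _{c}r/c$. By the case of equality in (\ref{ord}),
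for each $p\in P_{1}\times \ldots \times P_{c}$ there is a unique
$a(p)\in v(\det W)$ with
\begin{equation*}
\ell (a(p))=\nu (\Lambda )+p_{1}+\ldots +p_{c}.
\end{equation*}

Step 3: Return to $\mathbb{Z}^{k}$.

Fix $p^{0}\in P_{1}\times \ldots \times P_{c}$. For $x\in P_{i}$ let
$a_{i}(x)$ be the value of $a$ at the point obtained from $p^{0}$ by changing
its $i$-th entry to $x$. Each $a_{i}$ is injective. For every $p$ we have
\begin{equation*}
a_{1}(p_{1})+\ldots +a_{c}(p_{c})=a(p)+(c-1)a(p^{0}),
\end{equation*}
since the two sides are sums of $c$ elements of $v(V)$ with the same image
under $\ell $. So we may take $T_{1}=a_{1}(P_{1})-(c-1)a(p^{0})$, and
$T_{i}=a_{i}(P_{i})$ for $i>1$.
\end{proof}

\section{Counting sections on \'{e}tale covers\label{count}}

One checks that $\epsilon _{c}\,c^{-c-1}\geq \gamma _{c}$, with equality for
$c\leq 2$. So Theorem \ref{main} follows from Proposition \ref{cut} and the
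next result.

\begin{theorem}
\label{ineq}Let $Z$ be an irreducible subvariety of codimension $c$ of an
abelian variety $A$, and suppose that an ample line bundle $L$ cuts out $Z$
continuously. Then
\begin{equation*}
h^{0}(L)\geq \frac{\epsilon _{c}}{c^{c+1}}\left( 1+\frac{1}{c}\right)
^{\kappa (Z)}.
\end{equation*}
\end{theorem}

\begin{proof}
We keep the notation $B$, $\bar{A}$, $\bar{Z}$, $\bar{X}$ of \S \ref{cont},
and put
\begin{equation*}
d=h^{0}(L),\qquad b=\dim B,\qquad \kappa =\kappa (Z),\qquad
k=\dim Z=b+\kappa .
\end{equation*}
We may assume $\kappa \geq 1$.

Step 1: The covers.

Let $C\subset A$ be the abelian subvariety complementary to $B$ with respect
to $L$. It has dimension $\kappa +c$. Addition $B\times C\rightarrow A$ is an
isogeny, of some degree $e$, which pulls $L$ back to the product
$L_{B}\boxtimes L_{C}$ of its restrictions (\cite{BL}, \S 5.3). So if
$\delta =h^{0}(L_{B})$, then $h^{0}(L_{C})=ed/\delta $. For a positive integer
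$n$ consider
\begin{equation*}
\pi :B\times C\rightarrow A,\qquad \pi (x,y)=n(x+y).
\end{equation*}
Below, $o(1)$ refers to the limit $n\rightarrow \infty $. The induced isogeny
$C\rightarrow \bar{A}$ has degree
\begin{equation*}
q=e\,n^{2(\kappa +c)},
\end{equation*}
and $\deg \pi =q\,n^{2b}$. We have $\pi ^{-1}(Z)=B\times Z^{\prime }$, where
$Z^{\prime }\subset C$ is the preimage of $\bar{Z}$. Let $m$ be the number of
irreducible components of $Z^{\prime }$. They are permuted transitively by
$\ker \pi $, and are desingularized by the connected components of
$X^{\prime }=\bar{X}\times _{\bar{A}}C$.

Let $H_{B}$ and $H_{C}$ be the $ck$-th powers of very ample line bundles on
$B$ and $C$, chosen independently of $n$. Put
\begin{equation*}
R_{B}=H^{0}(B,n^{*}L_{B}^{c}\otimes H_{B}).
\end{equation*}
For each component of $Z^{\prime }$, consider the sections of
$n^{*}L_{C}^{c}\otimes H_{C}$ over $C$ which vanish on all the other
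components, and restrict them to the given one. The dimensions of the $m$
resulting spaces add up to at most $h^{0}(C,n^{*}L_{C}^{c}\otimes H_{C})$. Let
$R_{C}$ be one of smallest dimension, and let $Z_{0}^{\prime }$ and
$X_{0}^{\prime }$ be the corresponding components of $Z^{\prime }$ and
$X^{\prime }$. By Riemann-Roch
\begin{equation}
\dim R_{B}=(1+o(1))\,c^{b}\delta \,n^{2b},\qquad
\dim R_{C}\leq (1+o(1))\,\frac{c^{\kappa +c}d}{\delta }\cdot \frac{q}{m}.
\label{upper}
\end{equation}
The direct image of $\omega _{X^{\prime }}$ on $\bar{X}$ is a sum of $q$ line
bundles $\omega _{\bar{X}}\otimes \beta $ with
$\beta \in \mathrm{Pic}^{0}(\bar{X})$, and the components of $X^{\prime }$ are
isomorphic. So by (\ref{chi})
\begin{equation}
h^{0}(\omega _{X_{0}^{\prime }})\geq \frac{q}{m}.  \label{forms}
\end{equation}

Step 2: A balanced space of conormal sections.

Let $Z_{0}=B\times Z_{0}^{\prime }$ and let $G\subset \ker \pi $ be its
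stabilizer. Then $|G|=q\,n^{2b}/m$ is the degree of $Z_{0}\rightarrow Z$.
Since
\begin{equation*}
|G|\cdot (L^{k}\cdot Z)=(\pi ^{*}L)^{k}\cdot Z_{0}\geq n^{2k},
\end{equation*}
we have $|G|\rightarrow \infty $. Let $\Gamma \subset \hat{A}$ be the kernel
of $\pi ^{*}$. It is the character group of $\ker \pi $, and so it maps onto
the character group $\hat{G}$. For $\alpha \in \Gamma $, the sections of
$L\otimes \alpha $ pull back to eigenvectors in $H^{0}(\pi ^{*}L)$ for the
corresponding character.

Let $U\subset \hat{A}^{c}$ be the open set given by the hypothesis. The group
$\Gamma $ contains all $n$-torsion points, so $\Gamma ^{c}$ becomes
equidistributed in $\hat{A}^{c}$. The complement of $U$ is closed and has
measure zero, so it contains a proportion $o(1)$ of $\Gamma ^{c}$.

Choose a maximal collection of $c$-tuples in $U\cap \Gamma ^{c}$ such that all
the entries of all the tuples have distinct images in $\hat{G}$. Let $\eta $
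be the proportion of $\hat{G}$ which is not used. The tuples whose entries
have distinct unused images make up a proportion at least
$\eta ^{c}-\binom{c}{2}/|G|$ of $\Gamma ^{c}$. By maximality they lie outside
$U$. Thus $\eta =o(1)$.

For each tuple in the collection take sections $s_{1},\ldots ,s_{c}$ as in the
hypothesis, pull them back by $\pi $, and form their differentials along
$Z_{0}$. Let $W$ be the span of all the resulting sections of
$\mathcal{N}^{\vee }\otimes \pi ^{*}L$. These sections are eigenvectors of $G$
with distinct characters, so
\begin{equation}
\dim W=(1-o(1))\,n^{2b}\,\frac{q}{m}.  \label{dimW}
\end{equation}

We now pass to power series at a general point $(x_{0},y_{0})$ of $Z_{0}$.
Take local coordinates $z_{1},\ldots ,z_{b}$ on $B$ and
$z_{b+1},\ldots ,z_{k}$ on $Z_{0}^{\prime }$ which are affine coordinates in
the embeddings given by the two very ample line bundles. Trivialize $H_{B}$
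and $H_{C}$ by powers of the equations of the hyperplanes at infinity. Then
every monomial $z^{a}$ with $a\in \{0,\ldots ,c\}^{k}$ is the restriction of a
section of
\begin{equation*}
H=H_{B}\boxtimes H_{C}.
\end{equation*}
Trivialize $n^{*}L_{B}$ near $x_{0}$. Near $y_{0}$, trivialize $n^{*}L_{C}$
and the conormal bundle of $Z_{0}^{\prime }$ in $C$, and hence also
$\omega _{X_{0}^{\prime }}$. In this way
\begin{equation*}
W\subset \mathcal{O}^{c},\qquad
R_{B}\subset \mathbb{C}[[z_{1},\ldots ,z_{b}]],\qquad
R_{C},\ H^{0}(\omega _{X_{0}^{\prime }})\subset
\mathbb{C}[[z_{b+1},\ldots ,z_{k}]].
\end{equation*}
The rank of a subspace of $W$ is the dimension of its span over the function
field of $Z_{0}$, and so it is preserved by $G$. By Lemma \ref{group}, $W$ is
balanced.

Step 3: The count.

Apply Lemma \ref{extend} on $B\times C$ with $Y=B\times Z^{\prime }$ and
$M=\pi ^{*}L$. For $\sigma $ take the product of a volume form on $B$ with an
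element of $H^{0}(\omega _{X_{0}^{\prime }})$, extended by zero to the other
components of $B\times X^{\prime }$. The resulting section of
$\pi ^{*}L^{c}\otimes H$ vanishes on all components of $Y$ other than $Z_{0}$.
So by the K\"{u}nneth formula
\begin{equation*}
z^{a}\cdot H^{0}(\omega _{X_{0}^{\prime }})\cdot \det W\subset R_{B}\otimes
R_{C}\qquad \text{for all }a\in \{0,\ldots ,c\}^{k}.
\end{equation*}
Put
\begin{equation*}
F_{B}=v(R_{B})\subset \mathbb{Z}^{b},\qquad
F_{C}=v(R_{C})\subset \mathbb{Z}^{\kappa },\qquad
\Omega =v(H^{0}(\omega _{X_{0}^{\prime }}))\subset \mathbb{Z}^{\kappa }.
\end{equation*}
The set $v(R_{B}\otimes R_{C})$ contains $F_{B}\times F_{C}$ and has the same
cardinality, so the two are equal. Take $T_{1},\ldots ,T_{c}$ as in
Proposition \ref{det}, and let
\begin{equation*}
S=T_{1}+\ldots +T_{c}+\{0,\ldots ,c-1\}^{k}.
\end{equation*}
Then
\begin{equation}
S+(\{0\}\times \Omega )+\{0,1\}^{k}\subset F_{B}\times F_{C},  \label{incl}
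\end{equation}
and $|S|\geq c^{k-1}\epsilon _{c}\dim W$ by Lemma \ref{bm}.

By (\ref{incl}) the projection of $S$ to $\mathbb{Z}^{b}$ lies in $F_{B}$. So
by (\ref{upper}) and (\ref{dimW}) some fiber
$S^{\prime }\subset \mathbb{Z}^{\kappa }$ of this projection has
\begin{equation*}
|S^{\prime }|\geq \frac{|S|}{|F_{B}|}\geq (1-o(1))\,
\frac{c^{\kappa -1}\epsilon _{c}}{\delta }\cdot \frac{q}{m}.
\end{equation*}
Again by (\ref{incl}), $S^{\prime }+\Omega +\{0,1\}^{\kappa }\subset F_{C}$.
So Lemma \ref{bm} gives
\begin{equation*}
|F_{C}|^{1/\kappa }\geq |S^{\prime }|^{1/\kappa }+|\Omega |^{1/\kappa }.
\end{equation*}
We substitute (\ref{upper}) and (\ref{forms}), multiply by
$(\delta m/q)^{1/\kappa }$, and let $n\rightarrow \infty $. Since
$\delta \geq 1\geq \epsilon _{c}/c$, the result is
\begin{equation*}
\left( c^{\kappa +c}d\right) ^{1/\kappa }\geq
\left( c^{\kappa -1}\epsilon _{c}\right) ^{1/\kappa }+\delta ^{1/\kappa }\geq
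(c+1)\left( \frac{\epsilon _{c}}{c}\right) ^{1/\kappa }.
\end{equation*}
Raising this to the power $\kappa $ proves the theorem.
\end{proof}

\section{Examples\label{ex}}

We first show that the bound (\ref{range}) cannot be replaced by anything
larger than $2^{g-1}$. Let $(A^{\prime },\Theta )$ be a simple principally
polarized abelian variety of dimension $g\geq 2$, let $\tau $ be a point of
order two, and let $D$ be the image of $\Theta $ in
\begin{equation*}
A=A^{\prime }/\langle \tau \rangle .
\end{equation*}
The prime divisor $D$ pulls back to the sum of $\Theta $ and its translate by
$\tau $. These two divisors are distinct and they meet, so $D$ is not normal.
Their sum has degree $2^{g}$, so $D$ has degree $2^{g-1}$.

Next, $\kappa (Z)$ cannot be replaced by $\dim Z$ in Theorem \ref{main}. Let
$(A_{1},\Theta _{1})$ and $(A_{2},\Theta _{2})$ be principally polarized, with
$\Theta _{1}$ irreducible, and let
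\begin{equation*}
D=2(\Theta _{1}\times A_{2})+(A_{1}\times \Theta _{2}).
\end{equation*}
Then $Z=\Theta _{1}\times A_{2}$ is a component of the locus where
$(A_{1}\times A_{2},D)$ is not log canonical. The degree of $D$ is
$2^{\kappa (Z)+1}$, whatever the dimension of $A_{2}$.

Finally, the base in Theorem \ref{ineq} must tend to $1$ as $c$ grows. Let
$(A_{0},\Theta )$ be principally polarized with $\Theta $ irreducible. On
$A=A_{0}^{c}$ let $x_{1},\ldots ,x_{c}$ be the projections to $A_{0}$, let
$x_{0}$ be their sum, and put
\begin{equation*}
L=\mathcal{O}_{A}\left( \sum\nolimits_{i=0}^{c}x_{i}^{*}\Theta \right)
,\qquad Z=\Theta \times \ldots \times \Theta .
\end{equation*}
Any $c$ of the maps $x_{0},\ldots ,x_{c}$ give an isomorphism
$A\cong A_{0}^{c}$. So each $L(-x_{i}^{*}\Theta )$ is a principal
polarization, and its general twist has a section which does not vanish
identically on $Z$. Thus $L$ cuts out $Z$ continuously. Here
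\begin{equation*}
\kappa (Z)=g-c,\qquad h^{0}(L)=(c+1)^{g/c}.
\end{equation*}
So the base $1+\frac{1}{c}$ in Theorem \ref{ineq} cannot be raised above
$(c+1)^{1/c}$. Theorem \ref{simple} may still hold with a base independent of
$c$, but a proof would have to use more than the conclusion of Proposition
\ref{cut}.

\section{Appendix: Balanced families of vectors}

Lemma \ref{same} is a complex analogue of the same-type lemma of
B\'{a}r\'{a}ny and Valtr \cite{BV}. To get a good constant we first put the
vectors in approximately isotropic position, as in the work of Forster
\cite{F}.

\begin{proof}[Proof of Lemma \ref{same}]
The members of a balanced family are non-zero, which settles the case $c=1$.

Let $c=2$, and group the $u_{j}$ into classes of proportional vectors. Each
class has at most $r/2$ members. If some class has at least $r/3$ members, let
it be $J_{1}$. Otherwise form $J_{1}$ by adding classes until its size first
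reaches $r/3$. In both cases $r/3\leq |J_{1}|\leq 2r/3$, and we let $J_{2}$ be
the complement.

Now let $c\geq 3$. For a positive definite hermitian form $h$ of determinant
one on $\mathbb{C}^{c}$, put
\begin{equation*}
\Psi (h)=\frac{1}{r}\sum\nolimits_{j}\log h(u_{j},u_{j}).
\end{equation*}
By Hadamard's inequality, applied to the bases in (\ref{rh}), $\Psi $ is
bounded below. Fix $h$ with $\Psi (h)\leq \inf \Psi +\frac{1}{10c}$, and
rescale the $u_{j}$ to have length one. If $\phi $ is a linear functional of
norm one, the form $2^{-1/c}(h+|\phi |^{2})$ also has determinant one.
Therefore
\begin{equation}
\frac{1}{r}\sum\nolimits_{j}|\phi (u_{j})|^{2}\geq
\frac{1}{r}\sum\nolimits_{j}\log \left( 1+|\phi (u_{j})|^{2}\right) \geq
\frac{\log 2}{c}-\frac{1}{10c}>\frac{1}{2c}.  \label{iso}
\end{equation}

Let $\rho =\frac{1}{5}c^{-3/2}$. The unit sphere has a $\rho $-net with at
most $(3/\rho )^{2c}=(225c^{3})^{c}$ points, so it can be partitioned into at
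most that many cells of diameter $\leq 2\rho $. Call $u_{j}$ \textit{heavy} if
its cell contains at least $\epsilon _{c}r$ members of the family. At most
$r/(4c)$ members are not heavy. So by (\ref{iso}), for every linear functional
$\phi $ there is a heavy vector $u$ with
\begin{equation}
|\phi (u)|\geq \frac{\Vert \phi \Vert }{2\sqrt{c}}.  \label{heavy}
\end{equation}
In particular the heavy vectors span $\mathbb{C}^{c}$. Choose heavy vectors
$e_{1},\ldots ,e_{c}$ with $|\det (e_{1},\ldots ,e_{c})|$ maximal, and let
$\phi _{1},\ldots ,\phi _{c}$ be the dual basis. By Cramer's rule
$|\phi _{l}(u)|\leq 1$ for all heavy $u$. So (\ref{heavy}) gives
$\Vert \phi _{l}\Vert \leq 2\sqrt{c}$.

Let $J_{i}$ be the set of $j$ such that $u_{j}$ lies in the cell of $e_{i}$.
Then $|J_{i}|\geq \epsilon _{c}r$. If $j_{i}\in J_{i}$ for all $i$, then
\begin{equation*}
|\phi _{l}(u_{j_{i}})-\phi _{l}(e_{i})|\leq 4\sqrt{c}\,\rho <\frac{1}{c}
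\end{equation*}
for all $i$ and $l$. So the $c\times c$ matrix $(\phi _{l}(u_{j_{i}}))$
differs from the identity by less than $1/c$ in each entry, and is invertible.
\end{proof}

\end{document}
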